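\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{teor}{Theorem}[section]
\newtheorem{lema}[teor]{Lemma}
\newtheorem{coro}[teor]{Corollary}
\newtheorem{prop}[teor]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teor]{Definition}
\newtheorem{eje}[teor]{Example}
\newtheorem{nota}[teor]{Remark}
\numberwithin{equation}{section}

\def\N{\mathbb N}\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}
\def\OO{\mathcal O}\def\hO{\widehat{\mathcal O}}
\def\NN{\mathcal N}\def\KK{\mathcal K}\def\MM{\mathcal M}
\def\FF{\mathcal F}\def\EE{\mathcal E}\def\Sum{\mathcal S}
\def\mm{\mathfrak m}\def\pp{\mathfrak p}
\def\d{\partial}\def\db{\bar\partial}\def\e{\varepsilon}
\def\px{\mathsf x}\def\pu{\mathsf u}\def\ps{\mathsf s}\def\pt{\mathsf t}
\def\LL{\mathsf L}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}

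\begin{document}

\title[Multisummability for singular Pfaffian systems]{Multisummability of formal solutions of nonlinear singular Pfaffian systems in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define multisummability for power series in several variables and prove that every formal solution of a nonlinear analytic Pfaffian system is multisummable, provided it is not contained in the singular set. There is no restriction on the dimension or on the singularity. The method is stable under products and includes $k$--summability with respect to every analytic germ. Its sums are canonical and give true solutions on finitely many domains that fill a neighborhood of the singular point up to a null set. The proof monomializes the system by divergent maps, which are summed along with the solution. Convergent blow-ups are shown to be insufficient.
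\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to extend to several variables the theorem that formal solutions of analytic differential equations are multisummable.

In one variable, a formal power series solution of an analytic ordinary differential equation need not be $k$--summable for any $k$. It is, however, always multisummable in the sense of \'Ecalle, whatever the nature of the singular point. This was proved in \cite{BBRS} for linear equations and by Braaksma \cite{Br} in general; see also \cite{RS}.

The counterpart of such an equation in $d$ variables is a Pfaffian system
\begin{equation}\label{system}
Q(x,y)\,\frac{\d y}{\d x_i}=F_i(x,y),\qquad i=1,\dots,d,
\end{equation}
where $x\in\C^d$, $y\in\C^N$, $Q\in\C\{x,y\}$ and $F_i\in\C\{x,y\}^N$. By a \emph{formal solution} we mean a solution $\hat y\in\C[[x]]^N$ with $\hat y(0)=0$ and $Q(x,\hat y)\neq0$. For instance, a smooth formal leaf of a singular holomorphic foliation, not contained in the singular set, is the graph of a formal solution.

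G\'erard and Sibuya \cite{GS} and Majima \cite{Maj} studied systems with poles on the coordinate hyperplanes, under hypotheses on the linear parts. Summability in that setting is discussed in \cite{CM}. For linear integrable systems, the formal structure after blow-ups is due to Kedlaya \cite{K1,K2} and Mochizuki \cite{Mo}, and the asymptotic theory to Sabbah \cite{Sa} and Mochizuki. As for summation methods, Tougeron \cite{To} and van den Dries and Speissegger \cite{DS} developed multisummability in the positive real direction, and Carrillo \cite{Ca} studied monomial multisummability by Borel--Laplace transforms. The notion of $k$--summability in a monomial was introduced in \cite{CDMS} and extended to analytic germs in \cite{MS}. Carrillo, Mozo-Fern\'andez and Sch\"afke \cite{CMS} proved that essentially different methods of this kind share only convergent series. They also observed that sums of summable series do not form a class stable under products, which left open what multisummability in several variables should be.

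We give a definition, and prove that \emph{every formal solution of \eqref{system} is multisummable} (Theorems \ref{main} and \ref{algebra}). Nothing is assumed about $d$, $N$, the set $Q=0$, the linear part or integrability. Multisummable series form a differential algebra with a canonical summation, and this algebra contains all $P$-$k$--summable series. Concretely, there are finitely many formal maps $\pi$ such that $\pi$ and $\hat y\circ\pi$ are multisummable in monomials, and the images of the sums of these maps cover a neighborhood of the origin. One obtains in this way true solutions asymptotic to $\hat y$ (Theorem \ref{cover}). It also follows that every formal invariant hypersurface of a codimension one foliation has a multisummable equation (Corollary \ref{hyper}).

The main obstacle is that the hypersurface $Q(x,\hat y)=0$, and the turning locus of the variational equation, are only formal. Analytic blow-ups cannot resolve them in general. The maps $\pi$ must therefore be allowed to diverge, already for $d=2$ (Example \ref{example}). We resolve the system over a Noetherian ring made of all formal solutions of all systems \eqref{system}, and sum the resolution and the solution in a single induction on $d$.

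Several ingredients have known sources. We use Kedlaya's theorem for excellent schemes. The ring just mentioned is an analytic relative of the rings of differentially algebraic series in \cite{DL,vdD}. We describe summability by almost holomorphic functions, following an idea of Dyn'kin \cite{Dy}; the description is close in spirit to those of \cite{MR,To,DS}. Correcting approximate solutions one level at a time goes back to \cite{RS}, and our monomialization follows Jung's method.

The paper is organized as follows. Section \ref{sec:formal} contains the formal results. Section \ref{sec:monomial} develops multisummability in monomials, and Section \ref{sec:levels} establishes it for systems in a prepared form. Section \ref{sec:main} contains the main theorems and their consequences.

\section{Remarks on series of finite type}\label{sec:formal}

We write $\N=\{0,1,\dots\}$, $\OO_d=\C\{x\}$ and $\hO_d=\C[[x]]$, where $x=(x',x_d)=(x_1,\dots,x_d)$. The maximal ideal of the ring of series in use is denoted by $\mm$. A series is \emph{normal} if it is a monomial times a unit. Factors of a normal series are normal. If $f,g$ are normal and $f-g$ is normal or zero, then one of $f,g$ divides the other \cite[Lemma 4.7]{BM}. A \emph{ramification} is a substitution $u\mapsto(u_1^h,\dots,u_d^h)$.

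For $\hat y\in(\mm\hO_d)^N$, let $L(\hat y)$ be the fraction field of the ring of all $g(x,\hat y)$ with $g$ convergent.

\begin{defi}
The tuple $\hat y$ is a \emph{leaf} if $L(\hat y)$ is stable under $\d_1,\dots,\d_d$, that is, if $\hat y$ is a formal solution of some system \eqref{system}. A series $f$ is \emph{of finite type} if $f-f(0)$ is a component of a leaf. These series form a set $\NN_d$.
\end{defi}

Two leaves can be juxtaposed, and any element of $\mm\hO_d\cap L(\hat y)$ can be adjoined to a leaf $\hat y$. Hence $\NN_d$ is a differential ring containing $\OO_d$. Let $\KK_d$ be its fraction field. In the same way,
\begin{equation}\label{closure}
z\in\hO_d^{\,n},\quad \d_iz_j\in\KK_d(z)\ \text{ for all }i,j\qquad\Longrightarrow\qquad z\in\NN_d^{\,n}.
\end{equation}
In particular, $\NN_d$ contains every series that is algebraic over $\KK_d$.

\begin{lema}\label{coefficients}
The coefficients of a series in $\NN_d$, expanded in powers of $x_d$, belong to $\NN_{d-1}$.
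\end{lema}

\begin{proof}
Put $t=x_d$ and let $\hat y=\sum y_n(x')t^n$ be a formal solution of \eqref{system}. Let $k_n=L(y_0)(y_1,\dots,y_n)$ and $k=\bigcup k_n$. Taylor expansion at $(x',0,y_0)$ shows that $L(\hat y)\subset k((t))$. Hence $\d_iy_n\in k$ for $i<d$.

Let $\delta$ be a derivation of $k$ vanishing on $k_n$, acting on coefficients. Then $v=\delta\hat y\in t^{n+1}k[[t]]^N$ solves $\d_tv=\d_y(F_d/Q)(x,\hat y)\,v$. The solutions of this equation in $k((t))^N$ form a finite dimensional $k$--space, so the orders of the nonzero ones are bounded. For large $n$ we get $v=0$, so $\delta=0$. Thus $k$ is algebraic over $k_n$.

For all large $n'$ we have $\d_ik_n\subset k_{n'}$. Since $k_{n'}$ is algebraic over $k_n$, it follows that $\d_ik_{n'}\subset k_{n'}$. So $(y_j-y_j(0))_{j\le n'}$ is a leaf.
\end{proof}

\begin{prop}\label{weierstrass}
The rings $\NN_d$ are stable under composition, implicit functions, and Weierstrass preparation and division. The ring $\NN_d$ is an excellent regular local ring with completion $\hO_d$.
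\end{prop}

\begin{proof}
Let $\hat y(v)$ be a leaf, and let $g(x)$ be part of a leaf $\hat z(x)$. Then $(\hat z(x),\hat y(g(x)+v))$ is a leaf in $(x,v)$. Setting $v=0$ and using Lemma \ref{coefficients} gives stability under composition. If $g$ has a formal inverse $h$, then $(h,\hat z\circ h)$ is a leaf by the chain rule. This gives inverse and implicit functions.

For division we use the classical device of a generic polynomial $P_\lambda=t^n+\lambda_1t^{n-1}+\dots+\lambda_n$. Given $f(x',t)\in\NN_d$, write formally
\[
f=qP_\lambda+\sum_{j<n}r_j(x',\lambda)t^j .
\]
Let $\lambda=\sigma(\rho)$ express the coefficients through the roots $\rho_1,\dots,\rho_n$. Choose a leaf $\hat y(x',\rho)$ that contains the $f(x',\rho_i)-f(0)$ and whose components are permuted by the symmetric group. By Lagrange interpolation, $r_j(x',\sigma(\rho))$ is an invariant element of $L(\hat y)$.

By \cite{Car}, the invariants of $\C\{x',\rho,y\}$ are the convergent series in $x'$, $\sigma(\rho)$ and finitely many further invariant polynomials $I_l$ without constant term. Write $I_l(\rho,\hat y)=\hat z_l(x',\sigma(\rho))$. Averaging shows that the invariant subfield of $L(\hat y)$ is $L(\hat z)$. This subfield is stable under the invariant derivations $\d/\d x_i$ and $\d/\d\lambda_j$. So $\hat z$ is a leaf, and the $r_j$ and $q$ are of finite type. If $f$ is regular of order $n$ in $t$, the implicit function theorem solves $r_j(x',\lambda)=0$ for $\lambda$. This proves preparation. Substituting this $\lambda(x')$ in the generic division of another series proves division.

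R\"uckert's induction now shows that $\NN_d$ is Noetherian. By \eqref{closure} and Lemma \ref{coefficients} it is local, with maximal ideal $(x_1,\dots,x_d)$ and completion $\hO_d$. Hence it is regular. Since it carries the derivations $\d_i$, it is excellent and satisfies the Jacobian criterion at every prime \cite[\S40, Theorem 102]{Mat}.
\end{proof}

The \emph{variational equation} of \eqref{system} along $\hat y$ is $dv=Av$, where $A=\sum_i\d_y(F_i/Q)(x,\hat y)\,dx_i$.

\begin{lema}\label{integrable}
Every leaf is a formal solution of a system whose variational equation along it is integrable.
\end{lema}

\begin{proof}
Let $\pp$ be the kernel of $g\mapsto g(x,\hat y)$, and $R=\C\{x,y\}_\pp$. The vector fields $\xi_i=\d_i+Q^{-1}F_i\cdot\d_y$ preserve $\pp R$. Let $P=(P_1,\dots,P_h)$ be a minimal set of generators of $\pp R$. Its Jacobian matrix has rank $h$ modulo $\pp$. As $\xi_iP\equiv0$, so does $\d_yP$. Thus, for a suitable part $y'$ of $y$, the system $(x,y',P)$ has an invertible Jacobian matrix over $R$. We use the derivations dual to it.

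Write $\xi_i=\d_{x_i}+b_i\cdot\d_{y'}+c_i\cdot\d_P$, where $c_i\equiv0$ modulo $\pp$. Put
\[
b_i'=b_i-\sum_lP_l\,\d_{P_l}b_i,\qquad \xi_i'=\d_{x_i}+b_i'\cdot\d_{y'}.
\]
Then $\xi_i'\equiv\xi_i$, so $\hat y$ solves the system defined by the $\xi_i'$. Consequently the coefficients $e=\xi_i'b_k'-\xi_k'b_i'$ of $[\xi_i',\xi_k']$ lie in $\pp R$. Since $\d_{P_l}b_i'\equiv0$ and $\xi_i'$ preserves $\pp R$, we also have $\d_{P_l}e\equiv0$. Hence $e$ lies in $\pp^2R$. The curvature of the variational equation is the $y$--derivative of these brackets along $\hat y$, so it vanishes.
\end{proof}

By Proposition \ref{weierstrass}, $\Spec\NN_d$ is a nondegenerate differential scheme in the sense of \cite{K2,K3}. We can therefore use the following theorem of Kedlaya \cite[\S8]{K2}; see \cite[\S4]{K1} for the form of the regular parts.

\begin{teor}\label{kedlaya}
Let $0\ne q\in\mm\NN_d$, and let $dv=Av$ be integrable with coefficients in $\NN_d[1/q]$. There is a proper birational morphism $Y\to\Spec\NN_d$, with $Y$ regular, having the following property. At each closed point of $Y$ there are formal coordinates $t$ in which $q=0$ is given by $t_1\cdots t_r=0$. After adjoining roots of $t_1,\dots,t_r$, the system is equivalent, by a formal gauge transformation with poles on $q=0$, to a direct sum of systems
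\[
dv=\Big(d\phi+\sum_{i\le r}C_i\,\frac{dt_i}{t_i}\Big)v .
\]
Here the $C_i$ are commuting constant matrices, and the scalar $\phi$ is either zero or a unit divided by a nonconstant monomial in the adjoined roots.
\end{teor}

\begin{prop}\label{good}
Let $\hat y$ solve a system as in Lemma \ref{integrable}. There is a nonzero multiple $g\in\mm\NN_d$ of $Q(x,\hat y)$ with the following property. Let $x=\pi(u)$, with $\pi\in(\mm\NN_d)^d$ and $g\circ\pi$ normal, and put $m=u_1\cdots u_d$. After a ramification, there is $T\in GL_N(\NN_d[1/m])$ such that
\begin{equation}\label{gauge}
T^{-1}(\pi^*A)T-T^{-1}dT=\bigoplus_j\Big(d\phi_j+\sum_iR_{ij}\frac{du_i}{u_i}\Big).
\end{equation}
The $R_{ij}$ are constant matrices, and each $\phi_j$ is either zero or a unit divided by a nonconstant monomial.
\end{prop}

\begin{proof}
Apply Theorem \ref{kedlaya} with $q=x_1Q(x,\hat y)$. By \cite{RG}, $Y$ is dominated by the blow-up of an ideal generated by distinct nonzero series $g_1,\dots,g_n\in\NN_d$. Take $g=q\prod g_i\prod_{i<k}(g_i-g_k)$. If $g\circ\pi$ is normal, the ideal becomes principal, so $\pi$ lifts to a morphism $\Spec\hO_d\to Y$. The pull-backs of $t_1,\dots,t_r$ divide a power of $q\circ\pi$. Hence they are normal, and they acquire the required roots after a ramification. Pulling back and removing the logarithmic derivatives of units by a further gauge transformation, we get \eqref{gauge} with $T$ over $\hO_d[1/m]$. It remains to make $T$ of finite type.

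The projector onto the $j$th summand solves $d\Pi=[\pi^*A,\Pi]$, so its entries lie in $\KK_d$ by \eqref{closure}. The summand therefore has a basis over $\KK_d$. Let $\Omega$ be the connection matrix in this basis and $n_j$ the rank. Comparing traces in the two bases gives
\[
n_j\,d\phi_j=\tr\Omega-\frac{d\Delta}{\Delta}-\sum_i\tr R_{ij}\,\frac{du_i}{u_i},
\]
where $\Delta$ is a nonzero quotient of formal series. Contract with $u_i\d_i$ and expand in $u_i$. The last two terms have no pole. Let $p_i\phi_j$ be the part of $\phi_j$ with negative exponents in $u_i$. By Lemma \ref{coefficients} and \eqref{closure}, $p_i\phi_j\in\NN_d[1/m]$. The $p_i$ commute and preserve $\NN_d[1/m]$. Hence $\phi_j$ differs from an element of this ring by the power series $\prod_i(1-p_i)\phi_j$, whose exponential we absorb in $T$. Now \eqref{gauge} is a linear system for $T$ over $\KK_d$, and \eqref{closure} applies.
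\end{proof}

\section{Multisummability in monomials}\label{sec:monomial}

In this section we define the local model of our summation method and establish its basic properties.

A \emph{level} is a nonzero vector $\kappa\in\R^d$ whose entries are $0$ or at least $1$. Fix a \emph{direction} $\theta\in\R^d$, a \emph{weight} $a\in\R_{>0}^d$ and a small $\delta>0$. Let $S_\kappa(\delta)$ be the set of $u\in\C^d$ for which there is $\tau\in\R$ with
\[
|\tau|\langle\kappa,a\rangle\le\frac\pi2,\qquad u_i\neq0\ \text{ and }\ |\arg u_i-\theta_i-\tau a_i|<\delta\ \text{ whenever }\kappa_i\ne0 .
\]
For $d=1$ this is a sector of opening $\pi/\kappa+2\delta$. If $\kappa\le\kappa'$ entrywise, then $S_{\kappa'}(\delta)\subset S_\kappa(\delta)$. For a finite set $K$ of levels put
\[
\Theta_\delta(u)=\min\Big\{\prod_i|u_i|^{-\kappa_i}\ :\ \kappa\in K,\ u\notin S_\kappa(\delta)\Big\}\in(0,\infty],
\]
with $\min\emptyset=\infty$. A \emph{wall} is a set $\{\theta:\langle\alpha,\theta\rangle\in\sigma+2\pi\Z\}$ with $\alpha\in\N^d\setminus\{0\}$ and $\sigma\in\R$. A \emph{polysector around $\theta$} is a set $\{u: 0<|u_i|<r,\ |\arg u_i-\theta_i|<\delta\text{ for all }i\}$.

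\begin{defi}
A \emph{representative} of $\hat f\in\hO_d$ for $(K,\theta,a)$ is a $C^\infty$ function $f$ on a polydisk centered at $0$, with Taylor series $\hat f$, such that for some $c,\delta>0$
\begin{equation}\label{dbar}
|\d^\beta\db f|\le C_\beta\,e^{-c\Theta_\delta}\qquad\text{for every real partial derivative }\d^\beta .
\end{equation}
The series $\hat f$ is \emph{monomially multisummable with levels $K$} if it has a representative for every weight and every direction outside a fixed finite union of walls. We then write $\hat f\in\MM_d$.
\end{defi}

A function satisfying \eqref{dbar} is holomorphic on $\bigcap_{\kappa}S_\kappa(\delta)$, and its Taylor series does not involve $\bar u$.

\begin{lema}\label{watson}
\begin{enumerate}
\item Let $d=1$, and let $f$ represent $\hat f$. Then $\hat f$ is multisummable in the direction $\theta$ in the classical sense, with sum $f$.
\item For any $d$, a representative of the zero series vanishes on $\bigcap_\kappa S_\kappa(\delta)$.
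\end{enumerate}
\end{lema}

\begin{proof}
(1) Write $\db f=\sum_{k\in K}\mu_k$, where $\mu_k=O(e^{-c|t|^{-k}})$ vanishes on $S_k(\delta)$. Then $f$ is a holomorphic function plus the sum of the Cauchy transforms $f_k(t)=\frac1\pi\iint\mu_k(s)/(t-s)$. Expand the kernel in powers of $t/s$. On $S_k(\delta/2)$ the remainder of order $n$ is at most
\[
C|t|^n\iint|s|^{-n-1}e^{-c|s|^{-k}}\le C_1^{n+1}n!^{1/k}|t|^n .
\]
So $f_k$ is the $k$--sum of its expansion. Such a decomposition gives multisummability and computes the sum \cite[Chapter 10]{Ba}.

(2) Choose a vector $b$ of positive integers almost proportional to $a$, and a small $v$ with arguments close to $\theta$. Then $f(v_1t^{b_1},\dots,v_dt^{b_d})$ represents the zero series in the direction $0$, with levels $\langle\kappa,b\rangle$. By (1) and analytic continuation it vanishes for $0<t\le1$. Hence $f$ vanishes on an open part of $\bigcap_\kappa S_\kappa(\delta)$. The intersection of this set with a polydisk is connected, since it is defined by a convex condition on the arguments.
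\end{proof}

We now attach a sum to every direction, including those on walls. Let $\hat f\in\MM_d$ and $\theta\in\R^d$. For small $\e>0$ and $b\in(0,\e)^d$, the direction $\theta+b$ lies on no wall. A representative for the direction $\theta+b$ and the weight $b$ is holomorphic on a polysector around $\theta$ (take $\tau=-1$). After halving $\delta$, the same function is a representative for all $b'$ close to $b$. By Lemma \ref{watson} and the connectedness of $(0,\e)^d$, its germ on polysectors around $\theta$ depends on none of the choices. We call this germ the \emph{right sum} $\Sum_\theta\hat f$. If $\theta$ is on no wall, it is given by any representative for $\theta$.

\begin{prop}\label{operations}
\begin{enumerate}
\item The set $\MM_d$ contains $\OO_d$. It is stable under derivatives, substitution into convergent series, restriction to $u_i=0$ and exact division by normal elements of $\MM_d$. These operations create no new levels or walls. Right sums commute with derivatives and with substitution into convergent series.
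\item Let $\hat f\in\MM_d$, and let $\rho_i=c_is^{\beta_i}(1+\cdots)\in\mm\cap\MM_e$ be normal for $i=1,\dots,d$. Then $\hat f\circ\rho\in\MM_e$ and
\[
\Sum_\vartheta(\hat f\circ\rho)=\Sum_\theta\hat f\circ\Sum_\vartheta\rho,\qquad\text{where }\theta_i=\arg c_i+\langle\beta_i,\vartheta\rangle .
\]
The levels of $\hat f\circ\rho$ are those of $\rho$ and the vectors $\sum_i\kappa_i\beta_i$, for the levels $\kappa$ of $\hat f$. Its walls are those of $\rho$ and the preimages of those of $\hat f$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Derivatives and substitutions act on representatives, by the chain rule. On $u_1=0$ the levels with $\kappa_1\ne0$ do not contribute to $\Theta_\delta$, and $\theta_1$ can be chosen to avoid the walls that involve it. This gives restriction. If $u_1$ divides $\hat f$, the quotient is represented on the same polydisk by
\begin{equation}\label{division}
\int_0^1(\d_1f)(tu_1,u_2,\dots,u_d)\,dt,
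\end{equation}
because $\Theta_\delta$ does not decrease when $u_1$ is replaced by $tu_1$. Units are inverted by substitution into a convergent series.

(2) Fix a direction $\vartheta$ and a weight $b$, and put $a_i=\langle\beta_i,b\rangle>0$. By (1), $\rho_i$ has a representative $c_is^{\beta_i}U_i(s)$ with $U_i(0)=1$. Let $\kappa'=\sum\kappa_i\beta_i$, so that $\langle\kappa',b\rangle=\langle\kappa,a\rangle$. Near the origin, this representative of $\rho$ maps $S_{\kappa'}(\delta')$ into $S_\kappa(\delta)$ if $\delta'$ is small. Moreover $\prod|\rho_i|^{\kappa_i}$ is comparable to $\prod|s_j|^{\kappa_j'}$. So $f\circ\rho$ satisfies \eqref{dbar}. The formula for the sums follows since $(\vartheta+b,b)$ corresponds to $(\theta+a,a)$.
\end{proof}

\begin{lema}\label{Pk}
Let $\hat f$ be $P$-$k$--summable. Let $\pi$ be a convergent map with $\pi(0)=0$, such that its components and $P\circ\pi$ are normal or zero. After a ramification, $\hat f\circ\pi$ is monomially multisummable. If $P\circ\pi\ne0$, its right sums are $P$-$k$--sums of $\hat f$ composed with $\pi$.
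\end{lema}

\begin{proof}
By \cite[\S\S4, 5]{CMS}, $\hat f(x)=\hat g(P(x),x)$, where $\hat g(t,x)$ is $k$--summable in $t$ in all but finitely many directions. The coefficients are holomorphic on a polydisk that may depend on the direction. Choose an integer $h$ with $hk\ge1$, and a nonsingular direction of $\hat g(t^h,x)$. Complete the sector of its sum to a covering of a punctured disk by adding small sectors. On these, the Borel--Ritt--Gevrey theorem gives functions with the same Gevrey expansion. The differences are $O(e^{-c|t|^{-hk}})$. A partition of unity in $\arg t$ glues these functions into a representative with the single level $(hk,0,\dots,0)$. Now apply Proposition \ref{operations} to the map $((P\circ\pi)^{1/h},\pi)$.
\end{proof}

The last lemma of this section produces representatives from less regular functions. We write $\bar D=(\bar u_1\db_1,\dots,\bar u_d\db_d)$.

\begin{lema}\label{smoothing}
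Let $K\subset\N^d$. Let $f$ be bounded and $C^1$ on $\{0<|u_i|<r\text{ for all }i\}$, with $|\bar Df|\le Ce^{-c\Theta_{3\delta}}$. Then some $C^\infty$ function satisfying \eqref{dbar} near $0$ agrees with $f$ on a polysector around $\theta$.
\end{lema}

\begin{proof}
We work in a smaller polydisk of radius less than $1$. As $f$ is bounded, its distributional derivative $\db_if$ across the axes is the integrable function $O(e^{-c\Theta_{3\delta}}/|u_i|)$. For large $p$ and $\eta\in\{\delta,2\delta\}$,
\begin{equation}\label{slow}
\Theta_\eta(u)\ge p,\quad|u'-u|\le3p^{-2}\qquad\Longrightarrow\qquad\Theta_{\eta+\delta}(u')\ge p/2 .
\end{equation}
Indeed, let $\kappa\in K$. If $|u^\kappa|\le1/p$, then $|u'^\kappa|\le2/p$. Otherwise $u\in S_\kappa(\eta)$ and $|u_i|>1/p$ whenever $\kappa_i\neq0$, so the relevant arguments move by $O(1/p)$.

Let $\varphi$ be a product of radial test functions of integral one on the unit disk. Put $\varphi_p(u)=p^{4d}\varphi(p^2u)$ and $f_p=f*\varphi_p$. In one variable, a radial test function of integral zero is $\db$ of a test function. Hence $\varphi_2-\varphi_1=\sum\db_i\psi_i$ with test functions $\psi_i$. By scaling and \eqref{slow}, each derivative of $\db f_p$ and of $f_{2p}-f_p$ is $O(p^Ce^{-cp/4})$ on $\{\Theta_{2\delta}\ge p/2\}$, with $C$ depending on the derivative.

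By \eqref{slow} there are cutoffs $\chi_p$ supported in this set and equal to $1$ near $\{\Theta_\delta\ge p\}$, whose derivatives grow polynomially in $p$. The series
\[
\tilde f=f_{p_0}+\sum_{p=p_0,\,2p_0,\,4p_0,\dots}\chi_p\,(f_{2p}-f_p)
\]
converges in $C^\infty$. Near a point where $\Theta_\delta\ge p$, its first terms telescope to $f_p$. This gives \eqref{dbar}. It also gives $\tilde f=\lim f_p=f$ off the axes wherever $\Theta_\delta=\infty$.
\end{proof}

\section{Multisummability for systems with several levels}\label{sec:levels}

This section contains the analytic part of the proof. Let $0=\kappa_0\le\kappa_1\le\dots\le\kappa_n$ be distinct vectors in $\N^d$, with $n\ge1$. Fix a direction $\theta$ and a weight $a$, and put $\EE=\sum a_iu_i\d_i$. The unknown $z$ is divided into blocks $z_j$, each with an index $l(j)\in\{0,\dots,n\}$. We consider
\begin{equation}\label{prepared}
u^{\kappa_{l(j)}}\EE z_j+\Lambda_jz_j=\hat G_j(u,z),\qquad\text{where }\hat G(0,z)=0 .
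\end{equation}

\begin{teor}\label{levels}
Assume the following.
\begin{enumerate}
\item If $l(j)=0$, the eigenvalues of the matrix $\Lambda_j$ have positive real part.
\item If $l(j)\geq1$, then $\Lambda_j$ is a scalar and $\Lambda_je^{-i\langle\kappa_{l(j)},\theta\rangle}\notin(-\infty,0]$.
\item The series $\hat G$ has a representative $G$ for $\theta$, $a$ and the levels $(\kappa_l,0)$, $1\le l\le n$. (The direction and weight of $z$ play no role.)
\end{enumerate}
Then \eqref{prepared} has a unique formal solution with $\hat z(0)=0$, and this solution has a representative for $(\{\kappa_1,\dots,\kappa_n\},\theta,a)$.
\end{teor}

\begin{proof}
The lowest homogeneous part of the difference of two formal solutions is killed blockwise by $\Lambda_j$ or by $\EE+\Lambda_j$. This gives uniqueness.

After a rotation and multiplication by a constant, we may assume $\theta=0$ and $a_i\ge1$. Put $\zeta_l=u^{-\kappa_l}$ and $k_l=\langle\kappa_l,a\rangle$. Choose $\psi_j\in(-\pi/2,\pi/2)$, with $\psi_j=0$ if $l(j)=0$, and $\gamma>0$ such that $\Lambda_j'=e^{i\psi_j}\Lambda_j$ satisfies $\|e^{-s\Lambda_j'}\|\le Ce^{-\gamma s}$ for $s\ge0$. Let
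\[
\LL_j(Z)=u^{\kappa_{l(j)}}\EE Z_j+\Lambda_jZ_j-G_j(u,Z).
\]
In this proof, derivatives in $u$ are taken in the real and imaginary parts of the $\log u_i$. The function $G(0,\cdot)$ is holomorphic with zero Taylor series. Hence $G$ and each of its derivatives are $O(|u|)$.

We construct functions $Z^0,\dots,Z^n$ with small values. The function $Z^l$ is defined near $0$ on $S_{\kappa_l}(\delta_l)\cap(\C^*)^d$, with no angular condition for $l=0$. It has bounded derivatives up to the order $m_l=2(n-l)+1$, and it satisfies
\begin{equation}\label{stage}
|\bar DZ^l|+|\LL(Z^l)|=O(e^{-c|\zeta_{l+1}|}),\qquad |Z^l-Z^{l-1}|_{C^1}=O(e^{-c|\zeta_l|}).
\end{equation}
Here $\zeta_{n+1}=\infty$, and the second condition is for $l\ge1$. Fix $l$, and put $z=Z^{l-1}$, or $z=0$ if $l=0$.

\smallskip
\emph{Step 1. The domain and the flows.} Put $\varrho=\sum|u_i|^{1/a_i}$ and, for $l\ge1$, $\tau=\langle\kappa_l,\arg u\rangle/k_l$. Let $U\subset(\C^*)^d$ be given by
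\[
\varrho<r,\qquad k_l|\tau|<\frac\pi2+2\delta,\qquad|\arg u_i-a_i\tau|<\delta\ \text{ when }\kappa_{l,i}\ne0 ,
\]
with only the first condition if $l=0$. The quantities $\arg u_i-a_i\tau$ are constant on the complex orbits of $\EE$.

Fix $\delta$ so small that $|\psi_j|+\delta<\pi/2$ for all $j$. For small $r$ we also require that $z$ be defined on a fixed logarithmic neighborhood of $U$, and that $\db G=O(e^{-c_0|\zeta_{l+1}|})$ over $U$. Below, $C$ and the $c_i$ do not depend on $r$, while $\e$ denotes quantities tending to $0$ with $r$. Thus $|\zeta_{l'}/\zeta_{l''}|\le\e$ on $U$ for $l'<l''\le n$.

Call $j$ \emph{fast} if $l(j)\ge l$, and \emph{slow} otherwise. Define real vector fields $V_j=\sigma_j\EE+\overline{\sigma_j\EE}$, where $\sigma_j=-e^{i\psi_j}u^{\kappa_{l(j)}}$ for fast $j$ and $\sigma_j=-1$ for slow $j$. Put
\[
\LL_j'(Z)=\begin{cases}V_jZ_j-\Lambda_j'Z_j+e^{i\psi_j}G_j(u,Z),&j\text{ fast},\\
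V_jZ_j-\zeta_{l(j)}\big(\Lambda_jZ_j-G_j(u,Z)\big),&j\text{ slow}.\end{cases}
\]
Up to the term $\overline{\sigma_j\EE}\,Z_j$, this is $-e^{i\psi_j}\LL_j(Z)$ or $-\zeta_{l(j)}\LL_j(Z)$, respectively.

Let $l\ge1$. The functions $\LL(z)$ and $\bar Dz$ have bounded derivatives up to the order $m_l+1$, and they satisfy \eqref{stage} at the previous stage. Interpolation on logarithmic balls of fixed radius shows that $\LL'(z)$ and its derivatives up to the order $m_l$ are $O(e^{-c_1|\zeta_l|})$. We put $w=e^{-c_2|\zeta_l|}$, with $c_2<c_1$ small. For $l=0$ we put $w=1$. In both cases $\|\LL'(z)\|\le\e$, where
\[
\|v\|=\sup_U\,\max_{|\beta|\le m_l}|\d^\beta v|/w .
\]

Let $\chi$ be a cutoff depending on $\varrho/r$ and $\tau$. It equals $1$ where $\varrho\le r/2$ and $k_l|\tau|\le\pi/2+\delta$, and it vanishes near $\varrho=r$ and near $k_l|\tau|=\pi/2+2\delta$. For $l=0$ it depends only on $\varrho/r$.

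If $\sigma_j=-1$, let $\Phi_j^s$ be the flow of $V_j$. It is a translation in logarithmic coordinates and decreases every $|u_i|$. Otherwise let $\Phi_j^s$ be the flow of $\chi V_j$. The derivatives of this field are $O(\e)$, and $|V_j\zeta_l|\le k_l$. In all cases $\Phi_j^s$ maps $U$ into itself for $s\ge0$. By Gronwall's lemma, for small $r$ and $c_2$,
\begin{equation}\label{flow}
|\d^\beta\Phi_j^s|\le Ce^{\gamma s/4}\quad(1\le|\beta|\le m_l),\qquad w\circ\Phi_j^s\le e^{\gamma s/4}w .
\end{equation}
For slow $j$ we have in addition
\begin{equation}\label{radial}
\int_0^\infty(|\zeta_l|w)\circ\Phi_j^s\,ds=\frac{w}{c_2k_l}.
\end{equation}

\smallskip
\emph{Step 2. The correction.} Put $\Delta_j(v)=G_j(u,z+v)-G_j(u,z)$, and consider the equations
\begin{align*}
v_j&=\int_0^\infty e^{-s\Lambda_j'}\big[\LL_j'(z)+e^{i\psi_j}\Delta_j(v)\big]\circ\Phi_j^s\,ds,&&j\text{ fast},\\
v_j&=\int_0^\infty\big[\LL_j'(z)-\zeta_{l(j)}\big(\Lambda_jv_j-\Delta_j(v)\big)\big]\circ\Phi_j^s\,ds,&&j\text{ slow}.
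\end{align*}
On a fixed small ball for $\|\cdot\|$, the map $\Delta$ is $\e$--Lipschitz. For slow $j$ we have $|\zeta_{l(j)}|\le\e|\zeta_l|$. By \eqref{flow} and \eqref{radial}, the right-hand side is $C\e$--Lipschitz, and its norm at $v=0$ is at most $C\e$. For small $r$ it has a fixed point $v$.

Put $Z=z+v$. Differentiating along the flows gives $\LL'(Z)=0$ wherever $\chi=1$. Moreover $W:=|\bar DZ|\le Cw$ on $U$.

\smallskip
\emph{Step 3. Improving the bound for $\bar DZ$.} For $l\ge1$ put
\[
h=\big(\cos(k_l|\tau|-\delta)-(2\varrho/r)^{k_l}\big)_+,\qquad\Psi=c_3\,|\zeta_{l+1}|\,h^{k_{l+1}/k_l}.
\]
For $l=0$ put $h=(1-2\varrho/r)_+$ and $\Psi=c_3|\zeta_1|h^{k_1}$. For $l=n$, replace $|\zeta_{n+1}|$ by $L|\zeta_n|$ and $k_{n+1}$ by $k_n$, where $L$ is arbitrary. No constant will depend on $L$. Note that $\chi=1$ on the open set $\{h>0\}$.

The function $\Psi$ does not decrease along $\Phi_j^s$ if $l(j)\le l$. This is clear when $\sigma_j=-1$. For $l(j)=l\ge1$, let $\xi=(r/2\varrho)^{k_l}\zeta_l/|\zeta_l|$. On each orbit of $\EE$, $\xi$ is a positive multiple of $\zeta_l$, and $\Psi$ is a positive multiple of
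\[
\max\big(0,\ \re(e^{i\delta}\xi)-1,\ \re(e^{-i\delta}\xi)-1\big)^{k_{l+1}/k_l}.
\]
The flow moves $\xi$ in the direction $e^{i\psi_j}$, and $|\psi_j|+\delta<\pi/2$. This proves the assertion. If $l(j)>l$, then $|V_j\Psi|\le Cc_3|\zeta_{l+1}/\zeta_{l(j)}|\le\gamma/4$ for small $c_3$.

For $p>0$ put $E=we^{-\min(\Psi,p)}$ and $A_p=\sup_UW/E<\infty$. We have $E\circ\Phi_j^s\le e^{\gamma s/2}E$, and $W\le CE$ where $h=0$. If $c_2+c_3\le c_0$, then $\db G=O(E)$; for $l=n$ it vanishes over $U$. Hence the chain rule gives
\[
|\bar D(G(u,Z))|\le(C+\e A_p)E .
\]

Let $h(u)>0$, and let $j$ be fast. As long as the trajectory of $u$ stays in $\{h>0\}$, the map $\Phi_j^s$ is holomorphic near $u$, and there
\[
Z_j=e^{-s\Lambda_j'}Z_j\circ\Phi_j^s+e^{i\psi_j}\int_0^se^{-s'\Lambda_j'}G_j(u,Z)\circ\Phi_j^{s'}\,ds' .
\]
Apply $\bar D$, use \eqref{flow}, and let $s$ tend to the exit time from $\{h>0\}$. If this time is infinite, the first term tends to $0$. If it is finite, the first term is bounded by $CE(u)$, because $h=0$ at the exit point. So
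\[
|\bar DZ_j(u)|\le(C+C\e A_p)E(u).
\]
For slow $j$ the trajectory never leaves $\{h>0\}$, and $W\to0$ along it. Thus
\[
|\bar DZ_j(u)|\le\int_0^\infty\big(C\e|\zeta_l|(1+A_p)E\big)\circ\Phi_j^s(u)\,ds\le C\e(1+A_p)E(u),
\]
by \eqref{radial} and the monotonicity of $\Psi$. Altogether $A_p\le C+C\e A_p$. For small $r$ this bounds $A_p$ independently of $p$, so $W\le Ce^{-\Psi}$. For $l=n$, letting $L\to\infty$ gives $W=0$ on $\{h>0\}$.

Since $\LL'(Z)=0$ on $\{h>0\}$, we have $|\LL(Z)|\le CW$ there. Finally, $h$ has a positive lower bound near $0$ on $S_{\kappa_l}(\delta_l)$ if $\delta_l$ is small. So $Z^l=Z$ satisfies \eqref{stage}.

\smallskip
\emph{Step 4. Gluing.} We may take the $\delta_l$ decreasing. Let $\chi_l$ be a smooth function of the arguments, supported in $S_{\kappa_l}(\delta_l)$ and equal to $1$ on $S_{\kappa_l}(\delta')$, for a small $\delta'$. Put
\[
Z=Z^0+\sum_{l\geq1}\chi_l\,(Z^l-Z^{l-1}).
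\]
On $S_{\kappa_l}(\delta')$ the terms up to the index $l$ add up to $Z^l$. So \eqref{stage} gives $|\bar DZ|\le Ce^{-c\Theta_{\delta'}}$. By Lemma \ref{smoothing}, some smooth $\tilde Z$ satisfying \eqref{dbar} equals $Z^n$ on a polysector. There $\LL(\tilde Z)=0$. Letting $u\to0$ gives $\tilde Z(0)=0$. The Taylor series of $\LL(\tilde Z)$ is zero, so the Taylor series of $\tilde Z$ solves \eqref{prepared}.
\end{proof}

\section{Multisummability of formal solutions}\label{sec:main}

In one variable, a sum is attached to each direction of approach to the origin. In several variables we must also record the relative sizes of the coordinates, and ultrafilters are a convenient way to do so. Theorem \ref{cover} will express the result without them.

Let $\mathcal U$ be an ultrafilter on a set $I$. Families of complex numbers indexed by $I$ are identified when they agree on a set of $\mathcal U$. An \emph{infinitesimal point} of $\C^d$ is a $d$--tuple $\px$ of such families tending to $0$ along $\mathcal U$. If all coordinates of an infinitesimal point $\pu$ are nonzero, their arguments converge to a direction $\theta$. For $f\in\MM_d$ we then put $f[\pu]=(\Sum_\theta f)(\pu)$.

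By Proposition \ref{operations}, this evaluation is a ring homomorphism, and $f[\pu]$ tends to $f(0)$. In particular, $f[\pu]\ne0$ if $f$ is normal. Moreover $(f\circ\rho)[\ps]=f[\rho[\ps]]$ if the components of $\rho$ are normal and lie in $\mm\cap\MM_e$.

\begin{defi}
A \emph{chart} at $\px$ is a pair $(\pi,\pu)$ such that:
\begin{enumerate}
\item $\pi\in(\mm\NN_e)^d$, and its components are monomially multisummable with integer levels;
\item $\pu$ is an infinitesimal point of $\C^e$ with nonzero coordinates, and $\pi[\pu]=\px$.
\end{enumerate}
The chart is \emph{small} if $e<d$, or if $e=d$ and the Jacobian determinant of $\pi$ is normal. It is \emph{adapted} to $\FF\subset\NN_d$ if, for all $f\in\FF$, the series $f\circ\pi$ is normal or zero, and monomially multisummable with integer levels.
\end{defi}

If $(\rho,\ps)$ is a chart at $\pu$ with normal components, then $(\pi\circ\rho,\ps)$ is a chart at $\px$, called a \emph{refinement}. It is small if both charts are small, and it is adapted to $\FF$ if $(\pi,\pu)$ is.

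\begin{teor}\label{main}
For every finite set $\FF\subset\NN_d$ and every infinitesimal point $\px$ of $\C^d$, there is a small chart at $\px$ adapted to $\FF$.
\end{teor}

\begin{proof}
\emph{Step 0. Convergent series.} Suppose $\FF\subset\OO_d$. By \cite{Hi} there is a proper modification of a neighborhood of $0$ on which the product of the Jacobian and the nonzero elements of $\FF$ has normal crossings. Lift $\px$. By properness, the lift converges along $\mathcal U$. Take suitable coordinates at the limit, and discard those that vanish on the lift. This gives a convergent small chart adapted to $\FF$.

Applying this to the coordinates, to some monomials and to their differences, we obtain:
\begin{itemize}
\item[($*$)] Finitely many monomials in the variables of a chart can be totally ordered by divisibility, by refining it with a convergent small chart.
\end{itemize}

We now argue by induction on $d$, the case $d=0$ being trivial. Suppose that at some stage we obtain a chart $(\pi,\pu)$ at $\px$ with fewer than $d$ variables. Then we finish by applying the induction hypothesis at $\pu$ to $\FF\circ\pi$ and the coordinates. So we may assume that no small chart used below loses variables. Their Jacobians being nonzero, nonzero series then stay nonzero.

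Choose a leaf $\hat y$ whose components include the $f-f(0)$, $f\in\FF$, and a system for it as in Lemma \ref{integrable}. Let $g$ be given by Proposition \ref{good}, multiplied by the nonzero elements of $\FF$.

\smallskip
\emph{Step 1. Making $g$ normal.} After a linear change of coordinates, $g$ is a unit times a Weierstrass polynomial in $\NN_{d-1}[x_d]$. Let $W$ be the squarefree part of this polynomial. By induction there is a small chart at $\px'=(\px_1,\dots,\px_{d-1})$ in which the discriminant of $W$ is normal. By the Abhyankar--Jung theorem \cite{Ab}, the roots $h_j$ of $W$ become power series after a ramification. They are of finite type by \eqref{closure}. By induction again, we refine to a chart $(\pi',\ps)$ in which the $h_j$ and their differences are monomially multisummable with integer levels, and normal or zero.

Number the roots so that $|\px_d-h_j[\ps]|$ is least for $j=1$, and put $\pt=\px_d-h_1[\ps]$. If $\pt=0$, then $((\pi',h_1),\ps)$ is a chart at $\px$ with fewer variables. Otherwise $(s,t)\mapsto(\pi'(s),h_1(s)+t)$ and $(\ps,\pt)$ form a small chart at $\px$, in which
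\[
W=t\prod_{j>1}\big(t-(h_j-h_1)\big).
\]
By ($*$), we refine it so that, for each $j>1$, one of $t$ and $h_j-h_1$ divides the other. The constant term of the quotient is the limit of the quotient of the values. It is not $1$, because $|\pt|\le|\pt-(h_j-h_1)[\ps]|$. So each factor of $W$ is normal, and so is $g$. In particular, the nonzero elements of $\FF$ are normal from now on.

\smallskip
\emph{Step 2. Multisummable approximations.} After a ramification we have a small chart $(\pi,\pu)$ in which \eqref{gauge} holds. Put $\hat w=\hat y\circ\pi$, $\hat Q=Q(\pi,\hat w)$ and $m=u_1\cdots u_d$. Multiplying $T$ by a power of $m$, we can choose $q$ such that $T$, $m^qT^{-1}$ and $m^q/\hat Q$ are power series. Fix an integer $M$ larger than $4q$ and than all $\|R_{ij}\|$.

Number the variables so that $|\pu_d|$ is smallest. Let $w_0$ and $T_0$ be the truncations of $\hat w$ and $T$ modulo $u_d^{2Md+1}$. They are polynomials in $u_d$, with coefficients in $\NN_{d-1}$ by Lemma \ref{coefficients}. By induction, take a small chart at $(\pu_1,\dots,\pu_{d-1})$ adapted to these coefficients and to $u_1,\dots,u_{d-1}$, and keep the variable $u_d$. In the resulting refinement, $w_0$ and $T_0$ are monomially multisummable with integer levels.

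By ($*$) we may assume that one of $m^{2M}$ and $u_d^{2Md+1}$ divides the other. The value of $u_d^{2Md+1}/m^{2M}$ tends to $0$, so it is $m^{2M}$ that divides. Denote the new variables by $s$. Then
\begin{equation}\label{approx}
w_0\equiv\hat w,\qquad T_0\equiv T\pmod{m^{2M}\C[[s]]}.
\end{equation}
The series $x_i$, $u_i$, $w_0$ and $T_0$ are monomially multisummable in $s$, and the $u_i$ are normal. Consider their levels together with the exponents of the poles of the $\phi_j$. By ($*$) and Proposition \ref{operations}(2), a last refinement places all of these in a chain $\kappa_1\le\dots\le\kappa_n$ in $\N^d\setminus\{0\}$. We add a level if there is none.

\smallskip
\emph{Step 3. The prepared system.} Fix a weight $a$ and put $\EE=\sum a_is_i\d/\d s_i$. The series $\hat w$ solves
\[
\EE w=f(s,w):=\frac{\sum_iF_i(x(s),w)\,\EE x_i}{Q(x(s),w)} .
\]
Substitute $w=w_0+m^MT_0z$. We get $\EE z=H(s,z)$, where
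\[
H=m^{-M}T_0^{-1}\big(f(s,w_0+m^MT_0z)-\EE w_0\big)-T_0^{-1}(\EE T_0)z-M\frac{\EE m}{m}z .
\]
By \eqref{approx}, $\hat z=m^{-M}T_0^{-1}(\hat w-w_0)$ is a power series solution vanishing at $0$. It does not depend on $a$.

Let $O(m^k)$ stand for an element of $m^k\C[[s,z]]$. For $\Delta=O(m^M)$, the series $Q(x,\hat w+\Delta)$ is $\hat Q$ times a unit, and
\[
f(s,\hat w+\Delta)=\EE\hat w+A(\EE)\Delta+O(m^{2M-3q}),\qquad A(\EE)=O(m^{-2q}).
\]
Also $T_0^{-1}=T^{-1}+O(m^{2M-2q})$, and $\det T_0$ is normal. With \eqref{gauge} and \eqref{approx} this gives
\[
H_j=\Big(\EE\phi_j+\sum_i(R_{ij}-M)\frac{\EE u_i}{u_i}\Big)z_j+O(m^{M-4q}).
\]
Write $u_i=c_is^{\beta_i}(1+\cdots)$. If $\phi_j=0$, put $l(j)=0$ and $\Lambda_j=\sum_i\langle\beta_i,a\rangle(M-R_{ij})$. If $\phi_j=c_j's^{-\kappa_l}(1+\cdots)$, put $l(j)=l$ and $\Lambda_j=\langle\kappa_l,a\rangle c_j'$. Then
\[
\hat G_j=s^{\kappa_{l(j)}}H_j+\Lambda_jz_j
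\]
is a power series vanishing at $s=0$, and our equation takes the form \eqref{prepared}.

The series $\hat G$ is built from $x$, $u$, $w_0$, $T_0$ and $z$ by the operations of Proposition \ref{operations}(1). So condition (3) of Theorem \ref{levels} holds outside finitely many walls independent of $a$. Condition (1) holds by the choice of $M$. Condition (2) holds outside the walls $\langle\kappa_{l(j)},\theta\rangle\in\arg(-c_j')+2\pi\Z$. Therefore $\hat z$ is monomially multisummable with integer levels. So is $\hat w=w_0+m^MT_0\hat z$, and the chart is adapted to $\FF$.
\end{proof}

\begin{defi}
A series $\hat f\in\hO_d$ is \emph{multisummable} if, for every infinitesimal point $\px$, the series $\hat f$ and each of its derivatives become monomially multisummable in some chart at $\px$. If $(\pi,\pu)$ is such a chart for $\hat f$, the \emph{sum} of $\hat f$ at $\px$ is $\hat f[\px]=(\hat f\circ\pi)[\pu]$.
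\end{defi}

\begin{teor}\label{algebra}
\begin{enumerate}
\item Two charts at the same point have a common refinement. The sum $\hat f[\px]$ does not depend on the chart, and $\hat f=0$ if all its sums vanish.
\item Multisummable series form a differential algebra. It is stable under substitution into convergent series and under right composition with maps of finite type, in particular convergent ones. Summation commutes with sums, products and these compositions.
\item Every formal solution of \eqref{system} is multisummable. So is every series that is $P$-$k$--summable for some analytic germ $P$ and some $k>0$.
\end{enumerate}
\end{teor}

\begin{proof}
(1) Let $(\pi,\pu)$ and $(\pi',\pu')$ be charts at $\px$. Apply Theorem \ref{main} at the point $(\pu,\pu')$ to the coordinates and the components of $\pi(u)-\pi'(u')$. We get a chart $((\rho,\rho'),\ps)$ with normal components. The components of $\pi\circ\rho-\pi'\circ\rho'$ are normal or zero, and their values at $\ps$ vanish. So they are zero, and we have a common refinement. Refinement does not change the sum.

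If $\hat f\ne0$, choose a line $\gamma$ with $\hat f\circ\gamma\neq0$, and an infinitesimal $\pt\ne0$. In any refinement of the chart $(\gamma,\pt)$ the series $\hat f$ is normal. So $\hat f[\gamma(\pt)]\ne0$.

(2) By (1), finitely many multisummable series become monomially multisummable in a common chart, where Proposition \ref{operations} applies. Now let $g$ be a map of finite type with $g(0)=0$, and $(\pi',\pu')$ a chart at $\px'$ adapted to its components. Then $(g\circ\pi',\pu')$ is a chart at $g[\px']$. By (1), it has a refinement in which $\hat f$ is monomially multisummable. This treats $\hat f\circ g$. Derivatives are handled by the chain rule.

(3) The first assertion is Theorem \ref{main}, since $\NN_d$ is stable under derivatives. The second follows from Lemma \ref{Pk} and Step 0 of that proof, since $P$-$k$--summability is stable under derivatives \cite{MS}.
\end{proof}

\begin{teor}\label{cover}
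Let $\hat y$ be a formal solution of \eqref{system}. There are finitely many formal maps $\pi_\nu:(\C^{e_\nu},0)\to(\C^d,0)$ with $e_\nu\le d$, directions $\theta_\nu$, and polysectors $\Pi_\nu$ around $\theta_\nu$, with the following properties.
\begin{enumerate}
\item The maps $\pi_\nu$ and $\hat y\circ\pi_\nu$ are monomially multisummable. Their right sums $p_\nu$ and $w_\nu$ in the direction $\theta_\nu$ are defined on $\Pi_\nu$.
\item The sets $U_\nu=p_\nu(\Pi_\nu)$ cover a neighborhood of $0$. Those with $e_\nu<d$ have measure zero.
\item If $e_\nu=d$, then $U_\nu$ is open and $w_\nu=y_\nu\circ p_\nu$. The function $y_\nu$ is a holomorphic solution of \eqref{system} on $U_\nu$, and $Q(x,y_\nu)$ has no zeros.
\item For every $n$, this solution satisfies $y_\nu(x)-\hat y_{<n}(x)=O(|x|^n)$ on $U_\nu$, where $\hat y_{<n}$ is the Taylor polynomial of degree less than $n$.
\end{enumerate}
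\end{teor}

\begin{proof}
Consider a small chart adapted to $\hat y$, $Q(x,\hat y)$, the $x_i$ and the $x_i-x_k$. Let $\theta$ be its direction and $p,w$ the right sums, on a small polysector $\Pi$ around $\theta$. Suppose it has $d$ variables. Sums of normal series have no zeros on $\Pi$. So $p$ is a local biholomorphism, and $Q(p,w)$ has no zeros.

If $\Pi$ is small enough, then $p(u)=p(u')$ implies $w(u)=w(u')$. Otherwise there would be two sequences of counterexamples in polysectors shrinking to $\theta$. Along a nonprincipal ultrafilter they would give two charts at one point with different sums, contrary to Theorem \ref{algebra}(1). So $w=y\circ p$ with $y$ holomorphic. The formal identities
\[
Q(\pi,\hat y\circ\pi)\,\d_k(\hat y\circ\pi)=\sum_iF_i(\pi,\hat y\circ\pi)\,\d_k\pi_i
\]
pass to the sums, so $y$ solves \eqref{system}.

The components of $\pi$ generate a principal ideal $(u^\alpha)$, and $|u^\alpha|\le C|p(u)|$ on $\Pi$. The series $(\hat y-\hat y_{<n})\circ\pi$ is divisible by $u^{n\alpha}$. By \eqref{division}, the quotient has a representative on a domain independent of $n$. Lemma \ref{watson}(2) now gives (4).

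Fix such a $\Pi$ for each pair $(\pi,\theta)$ that occurs, and any small $\Pi$ if $\pi$ has fewer variables. Suppose no finite union of the sets $p(\Pi)$ contains a neighborhood of $0$. Then some ultrafilter on $I=\C^d$ contains their complements and all neighborhoods of $0$. The identity of $I$ is an infinitesimal point. By Theorem \ref{main}, one of the sets $p(\Pi)$ belongs to the ultrafilter, a contradiction.
\end{proof}

\begin{nota}
(1) For $d=1$, the only charts used in the proof of Theorem \ref{main} are ramifications. Hence, for any convergent arc $\gamma$, the series $\hat y(\gamma(t^h))$ is multisummable in the classical sense for some $h$. By Lemma \ref{watson} and Theorem \ref{algebra}, our sums at the infinitesimal points of $\gamma$ are its classical sums, taken on the right at singular directions.

(2) Theorem \ref{algebra} gives a canonical meaning to any polynomial or convergent expression in series that are summable with respect to different germs. This includes the product $\sum k!\,l!\,x_1^kx_2^l$ considered in \cite{CMS}. We have not decided whether formal solutions stay multisummable when $Q$ and the $F_i$ are themselves only multisummable.
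\end{nota}

The results also apply to formal invariant hypersurfaces that are singular.

\begin{coro}\label{hyper}
Let $\omega\neq0$ be a germ of holomorphic $1$--form at $0\in\C^{d+1}$. Let $\hat h$ be an irreducible formal series dividing $\omega\wedge d\hat h$. Then $\hat h$ is a unit times a multisummable series.
\end{coro}

\begin{proof}
In generic linear coordinates $\omega=Q\,dy-\sum F_i\,dx_i$ with $Q\neq0$. Up to a unit, $\hat h=y^n+\sum_k\lambda_k(x)y^{n-k}$. If $\hat h$ divides $Q$, it is convergent. Otherwise its roots $\eta_1,\dots,\eta_n$, taken in a finite extension of $\hO_d$, satisfy $Q(x,\eta_j)\neq0$ and $Q(x,\eta_j)\d_i\eta_j=F_i(x,\eta_j)$. Hence $\prod_jQ(x,\eta_j)$ and $\d_i\lambda_k\cdot\prod_jQ(x,\eta_j)$ are given by convergent series in $(x,\eta)$ that are symmetric in $\eta$. They are therefore convergent series in $(x,\lambda)$. So $\lambda$ is a leaf, and $\hat h\in\NN_{d+1}$.
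\end{proof}

We finish by showing that divergent charts cannot be avoided.

\begin{eje}\label{example}
Let $\hat E(t)=\sum(-1)^nn!\,t^{n+1}$ be Euler's series. The pair $\hat y_1=\hat E(x_2)$, $\hat y_2=\hat E(x_1-\hat y_1)$ is a formal solution of
\[
x_2^2\,dy_1=(x_2-y_1)\,dx_2,\qquad(x_1-y_1)^2\,dy_2=(x_1-y_1-y_2)(dx_1-dy_1).
\]
Let $\pt\neq0$ be infinitesimal and $\px=(\hat E[\pt],\pt)$. We claim that $\hat y$ is not monomially multisummable in any convergent chart $(\pi,\pu)$ at $\px$.

Suppose it is, and put $g=\pi_1-\hat E(\pi_2)$. Then $g\ne0$, because $\pi_2\ne0$ and $\hat E$ diverges. But $g[\pu]=0$ by Theorem \ref{algebra}, so $g$ is not normal. Hence $g$ vanishes on a formal arc $\gamma(t)$ with nonzero components. For a generic vector $v$,
\[
g(\gamma+\e v)=\e^r(ct^b+\cdots)+O(\e^{r+1}),\qquad r\ge1,\quad c\ne0 .
\]
Take $n$ large and $\xi\neq0$, and let $\gamma_\xi$ be a truncation of $\gamma+\xi t^nv$ at a high order. The components of $\gamma_\xi$ have the same leading terms as those of $\gamma$, and $g_\xi:=g\circ\gamma_\xi=c\,\xi^rt^{b+nr}+\cdots$.

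By Proposition \ref{operations}(2), the series $g_\xi$ and $\hat E(g_\xi)=\hat y_2\circ\pi\circ\gamma_\xi$ have walls independent of $\xi$. Take $\vartheta$ outside these walls, and choose $\xi$ so that $c\,\xi^re^{i(b+nr)\vartheta}$ is negative. Apply the composition formula to $\hat E\circ g_\xi$ on both sides of $\vartheta$. It shows that the two lateral sums of $\hat E$ along the negative axis coincide. This is false, as they differ by $\pm2\pi i\,e^{1/t}$.

On the other hand, $\hat y$ is monomially multisummable after the divergent change of variables $x_1=u_1+\hat E(u_2)$, $x_2=u_2$.
\end{eje}

\end{document}
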